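# The complex crown of a harmonic manifold, without homogeneity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Camporesi and Krötz found the maximal domain to which the Laplace eigenfunctions of a homogeneous harmonic space extend holomorphically. We remove the homogeneity assumption, show that the domain is a Stein Grauert tube, and prove that it is maximal in an intrinsic sense. The main step is to show that every non-flat, noncompact, simply connected harmonic manifold has, up to scale, the volume density of a real hyperbolic or Damek–Ricci space. It follows that such manifolds have purely exponential volume growth, and that the Lichnerowicz conjecture holds for all complete manifolds of finite volume.

## 1. Known results and new results

Throughout, $X$ is a complete, simply connected, noncompact, non-flat harmonic manifold of dimension $n=m+1$. Thus each $\exp_x$ is a diffeomorphism, and the volume form in polar coordinates is $\theta(r)\,dr\,dv$, with the same function $\theta$ at every point. For $\mu\in\mathbb C$ put
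$$\mathcal E_\mu=\{f\in C^\infty(X):\Delta f=\mu f\}.$$

### Previous work

On a symmetric space of noncompact type, all Laplace eigenfunctions extend holomorphically to the Akhiezer–Gindikin crown [AG], by Krötz and Schlichtkrull [KS]. This crown is the maximal Grauert domain [BHH].

For a Damek–Ricci space $S$, Camporesi and Krötz [CK] constructed a domain $\mathrm{Cr}(S)\subset S_{\mathbb C}$. They proved that it is the largest $S$-invariant domain of $S_{\mathbb C}$ to which all eigenfunctions extend. Roncal and Thangavelu [RT] later characterized certain Poisson integrals on these groups by holomorphic extension in the nilpotent variable. All these results use a transitive group. By Heber [He], a homogeneous $X$ is homothetic to a real hyperbolic or Damek–Ricci space.

For general $X$, Nikolayevsky [Ni] proved that $\theta$ is an exponential polynomial. Together with [RS], this implies exponential volume growth. Whether the growth is always *purely* exponential, meaning $\theta(r)\asymp e^{hr}$ for large $r$, is Question (A) of Knieper and Peyerimhoff [KP]. It remains a hypothesis in later work such as [BKP, De].

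The Lichnerowicz conjecture asserts that harmonic manifolds are flat or locally symmetric of rank one. Damek–Ricci spaces disprove it in general. For compact manifolds it was proved in the following cases:

- finite fundamental group [Sz];
- negative curvature [BCG];
- no focal points, or hyperbolic fundamental group [Kn].

It also holds in dimension at most five (see [Ni]).

### Results

**Theorem A.** After a constant rescaling of the metric,
$$\theta(r)=\bigl(2\sinh\tfrac r2\bigr)^{p}(\sinh r)^{q},\qquad p+q=n-1,\quad q\ge1. \tag{1}$$
Here either $p=0$, or $(p,q)=(\dim\mathfrak v,\dim\mathfrak z)$ for an H-type algebra $\mathfrak v\oplus\mathfrak z$.

With this normalization, define the **crown** of $X$ by
$$\Xi=\{v\in TX:|v|<\pi/2\},$$
and identify $X$ with the zero section. A complex structure on $\Xi$ is *adapted* [GS, LS] if $s+iy\mapsto y\dot\gamma(s)$ is holomorphic for every unit speed geodesic $\gamma$.

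**Theorem B (main theorem).**

1. $\Xi$ carries an adapted complex structure and is a Stein manifold.
2. Every $f\in\mathcal E_\mu$ has a holomorphic extension $\tilde f$ to $\Xi$. For $r<\pi/2$ there are constants $T=T(r)$ and $C=C(r,\mu,p,q)$ such that
$$|\tilde f(v)|\le C\|f\|_{L^2(\mathbb B(x,T))}\qquad(v\in T_xX,\ |v|\le r), \tag{2}$$
where $\mathbb B(x,T)$ is the geodesic ball.
3. For every $\mu\in\mathbb C$ and every sequence in $\Xi$ without accumulation point, there is $f\in\mathcal E_\mu$ with $\tilde f$ unbounded on that sequence. In particular, $\Xi$ is not a proper open subset of any connected complex manifold to which all of $\mathcal E_\mu$ extends.
4. If $X=S$ is a Damek–Ricci space, the identity of $S$ extends to an $S$-equivariant biholomorphism $\Xi\to\mathrm{Cr}(S)$.

So the extension and maximality theorem of [CK] holds without homogeneity. Even for Damek–Ricci spaces, the Stein property, the estimate (2) and the intrinsic maximality in part 3 go beyond [CK].

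**Corollary C.**

1. $X$ has purely exponential volume growth. Hence, by [Kn], it is Gromov hyperbolic and its geodesic flow is Anosov.
2. Every complete harmonic manifold of finite volume is flat or locally symmetric of rank one.

We do not decide whether non-homogeneous simply connected harmonic manifolds exist.

Sections 2–4 prove Theorem A and Corollary C. We continue the metric to complex time, find a complex focal submanifold, and deduce that $\theta$ has an imaginary period. Periodicity then forces $X$ to have a homogeneous limit at infinity. Sections 5 and 6 prove Theorem B.

We use the following standard facts. The manifold $X$ is Einstein and real-analytic, and has bounded curvature [Be, Ch. 6]. By the derivative estimates for Einstein metrics, all covariant derivatives of the curvature are then bounded. An absolutely convergent integral $\int_X K_1(d(x,z))K_2(d(y,z))\,dz$ of continuous radial kernels depends only on $d(x,y)$ [Sz].

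## 2. Continuation of the metric to complex time

Along a unit speed geodesic, use a parallel orthonormal frame of the normal bundle. Let $A,B$ be the $m\times m$ Jacobi tensors with
$$A(0)=B'(0)=0,\qquad A'(0)=B(0)=I.$$
The Jacobi tensor vanishing at $s$ with derivative $I$ is
$$A(t,s)=A(t)B(s)^T-B(t)A(s)^T.$$
Harmonicity says that
$$\det A(t,s)=\theta(t-s),\qquad\text{where }\theta(-t)=(-1)^m\theta(t). \tag{3}$$
By the Cauchy–Binet formula, the translates of $\theta$ span a finite-dimensional space. So $\theta$ is an exponential polynomial, as in [Ni], and in particular is entire. Put $u=\theta'/\theta$.

For real $t\neq0$ the matrix $M(t)=-A(t)^{-1}B(t)$ is symmetric, and
$$M'=(A^TA)^{-1}>0,\qquad A(t,s)=A(t)\bigl(M(t)-M(s)\bigr)A(s)^T. \tag{4}$$
Therefore
$$\theta(t)\theta(s)\det\bigl(M(t)-M(s)\bigr)=\theta(t-s). \tag{5}$$
Applying $\partial_t\partial_s\log$ to (5) and using (4) gives $\|A(t,s)^{-1}\|^2=-u'(t-s)$, in the Hilbert–Schmidt norm. Letting $s\to0$, we get
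$$\operatorname{tr}M'(t)=\|A(t)^{-1}\|^2=-u'(t). \tag{6}$$

Fix any $o\in X$. On an open set of the unit sphere $S_oX$, choose an analytic orthonormal frame of $v^\perp$. This defines $M_v(t)$ along $\gamma_v(t)=\exp_o(tv)$. In polar coordinates $g=dt^2+g_t$, and $g_t$ has matrix $M_v'(t)^{-1}$ in this frame.

**Lemma 1.** There is a coordinate ball $U_{\mathbb R}\subset S_oX$, the real part of a complex ball $U$, with the following property. As functions on $(0,\infty)\times U_{\mathbb R}$, the entries of $M_v(t)$ are algebraic over the ring $\mathcal R\subset\mathcal O(\mathbb C\times U)$ generated by $\mathcal O(U)$ and the real translates of $\theta$.

*Proof.* For a symmetric matrix $N$, let $P(N)\in\Lambda^m\mathbb R^{2m}$ be the exterior product of the rows of $(I,-N)$. It is polynomial in $N$. The standard symplectic form induces a symmetric or skew bilinear form $\beta$ on $\Lambda^m\mathbb R^{2m}$ such that
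$$\beta(P(N),P(N'))=\det(N-N').$$

Let $W_v$ be the span of $\{P(M_v(t)):t>0\}$. Choose $v_0$ where $\dim W_v$ takes its maximal value $k$. There are $t_1,\dots,t_k>0$ such that the vectors $P_j(v)=P(M_v(t_j))$ form a basis of $W_v$ for all $v$ near $v_0$. Choose $U$ around $v_0$ so small that this holds on $U_{\mathbb R}$, and that the frame and the $P_j$ extend holomorphically to $U$.

By (5), $N=M_v(t)$ solves the polynomial system
$$\begin{aligned}
P(N)\wedge P_1(v)\wedge\dots\wedge P_k(v)&=0,\\
\theta(t)\theta(t_j)\,\beta(P(N),P_j(v))&=\theta(t-t_j)\qquad(1\le j\le k).
\end{aligned} \tag{7}$$
The first equation is taken in $\Lambda^{k+1}(\Lambda^m\mathbb R^{2m})$. All coefficients lie in $\mathcal R$.

We claim that at $v=v_0$ the linearization of (7) in $N$ is injective for some $t>0$. Suppose not. On an interval where its rank is constant, choose a continuous nonvanishing family of real symmetric matrices $E(t)$ in its kernel. Then $dP_{M(t)}E(t)$ belongs to $W_{v_0}$ and is $\beta$-orthogonal to $W_{v_0}$.

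For $t\ne s$ in this interval, put $D=M(t)-M(s)$ and
$$\begin{aligned}
\phi(a,b)&=\det\bigl(D+aE(t)-bE(s)\bigr)\\
&=\beta\bigl(P(M(t)+aE(t)),\,P(M(s)+bE(s))\bigr).
\end{aligned}$$
At the origin, $\phi\ne0$ and $\phi_a=\phi_b=\phi_{ab}=0$. Hence
$$0=\partial_a\partial_b\log|\phi|\,(0,0)=\operatorname{tr}\bigl(D^{-1}E(s)D^{-1}E(t)\bigr).$$
Multiply by $(t-s)^2$ and let $s\to t$. This gives
$$\|M'(t)^{-1/2}E(t)M'(t)^{-1/2}\|^2=0,$$
a contradiction. The claim follows.

Let $\mathcal K$ be the fraction field of $\mathcal R$. By the claim, the Jacobian matrix of (7) has full column rank over the field $\mathcal K(M)$ generated by the entries of $M$. Every $\mathcal K$-derivation of $\mathcal K(M)$ therefore vanishes. In characteristic zero, this means that $\mathcal K(M)$ is algebraic over $\mathcal K$. ∎

Take the minimal polynomials of the entries of $M$, with denominators cleared. Let $0\ne\delta\in\mathcal O(\mathbb C\times U)$ be the product of their leading coefficients and discriminants. Fix $v\in U_{\mathbb R}$ with $\delta(\cdot,v)\not\equiv0$. For all but countably many $s>0$, this function has no zero on $s+i\mathbb R$.

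For such $s$ and any $L>0$, there are a thin open rectangle $Q\supset s+i[-L,L]$ and a small ball $U'$ about $v$ such that $\delta$ has no zero on
$$Y=Q\times U'. \tag{8}$$
Since $Y$ is simply connected, $M$ continues holomorphically to $Y$. The identity $\theta^2\det M'=1$ persists. Thus $g$ continues to a nondegenerate holomorphic metric on $Y$, for which $t\mapsto(s+t,v)$ is a geodesic.

## 3. Reflection at the first imaginary zero

Let $\tau\in(0,\infty]$ be the infimum of the $y>0$ with $\theta(iy)=0$. Suppose the matrix $M$ of a real geodesic continues holomorphically from a real interval to a domain in the upper half-plane. Then (5) gives
$$|\theta(t)|^2\det\bigl(2i\operatorname{Im}M(t)\bigr)=\theta(2i\operatorname{Im}t). \tag{9}$$
Just above the real interval, $\operatorname{Im}M>0$ because $M'>0$. By (9) and connectedness,
$$\operatorname{Im}M>0\quad\text{along any continuation within }0<\operatorname{Im}t<\tau/2. \tag{10}$$
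This use of positivity follows Lempert and Szőke [LS].

**Lemma 2.** $\tau<\infty$.

*Proof.* Suppose $\tau=\infty$. By (6), $\operatorname{tr}M+u$ is a real constant on $(0,\infty)$. By (8) and (10), $\operatorname{Im}u(s+iy)<0$ for all $y>0$ and all but countably many $s>0$. Continuity and the symmetry $u(-\bar t)=-\overline{u(t)}$ give $\operatorname{Im}u\le0$ on the upper half-plane, away from the poles.

A meromorphic function with this property has no poles there. So $0$ is the only zero of $\theta$. Hadamard's factorization theorem and parity give $\theta(t)=t^m$. The expansion $\theta(t)=t^m(1-\mathrm{Ric}(v,v)t^2/6+\cdots)$ shows that $X$ is Ricci-flat. Equality in Bishop's volume comparison then makes $X$ flat, contrary to assumption. ∎

From now on we scale the metric so that $\tau=\pi$. Let $q\ge1$ be the order of the zero of $\theta$ at $i\pi$.

The next proof is a complex analogue of the focal set argument in the Allamigeon–Warner theorem [Be, Ch. 5].

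**Proposition 3.** $\theta(i\pi-t)=(-1)^q\,\theta(i\pi+t)$ for all $t\in\mathbb C$.

*Proof.* Take $Y$ as in (8) with $L>\pi/2$, and let $w_0=\partial_t$ at the real point $(s,v)$. For $w$ in a small connected neighborhood of $w_0$ in the complex unit tangent bundle $\{g(w,w)=1\}$, the holomorphic geodesic $\gamma_w$ is defined on a fixed open rectangle $Q_0\supset i[-\pi/2,\pi/2]$. Shrink $Q_0$ so that $0$ is the only zero of $\theta$ in it.

Use orthonormal frames that depend holomorphically on $w$ and are real for real $w$. The tensors $A_w(t,t')$ are then holomorphic in all variables. The real vectors $w$ form a totally real submanifold of maximal dimension. Hence (3) holds for all $w$ and all $t,t'\in Q_0$.

*Step 1: $A_w(i\pi/2,-i\pi/2)$ has corank exactly $q$ for every $w$.*

First let $w$ be real. Then $M_w$ is holomorphic on $Q_0\setminus\{0\}$. Put $H(y)=\operatorname{Im}M_w(iy)$, and let $\xi\ne0$ be a real vector in $\ker H(\pi/2)$.

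By (10), the harmonic function $\xi^T\operatorname{Im}M_w(t)\xi$ is positive on $Q_0\cap\{0<\operatorname{Im}t<\pi/2\}$. It vanishes at $i\pi/2$. Hopf's boundary lemma gives $\xi^TH'(\pi/2)\xi<0$.

So $H'(\pi/2)$ is definite on $\ker H(\pi/2)$. It follows that $\det H$ vanishes at $\pi/2$ to order exactly $\dim\ker H(\pi/2)$. By (9), this order is $q$. By (4), the assertion holds for real $w$.

The vanishing of minors extends to complex $w$, so the corank is always at least $q$. It is at most $q$, since $\det A_w(t,-i\pi/2)$ vanishes to order $q$ at $t=i\pi/2$.

*Step 2: the focal submanifold.*

Let $x=\gamma_{w_0}(-i\pi/2)$. Let $\Sigma$ be a small neighborhood of $\dot\gamma_{w_0}(-i\pi/2)$ in the complex unit sphere of $T_xY$. Each $\zeta\in\Sigma$ equals $\dot\gamma_w(-i\pi/2)$ for a unique $w$ near $w_0$. For small $t$, set
$$F(t,\zeta)=\gamma_w(i\pi/2+t).$$
The derivative of $F$ in $\zeta$ is $\mathsf A(t)=A_w(i\pi/2+t,-i\pi/2)$, with values in $\dot\gamma_w^\perp$. Hence
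$$F^*\mathrm{vol}=\pm\theta(i\pi+t)\,dt\,d\zeta. \tag{11}$$

By Step 1 and the constant rank theorem, $\mathcal Z=F(0,\Sigma)$ is a complex submanifold of dimension $m-q$, after shrinking $\Sigma$. The vector $\eta(\zeta)=\partial_tF(0,\zeta)$ is a unit normal to $\mathcal Z$.

We check that $g$ is nondegenerate on $T\mathcal Z=\operatorname{im}\mathsf A(0)$. Let $K=\ker\mathsf A(0)$. The Wronskian identity $\mathsf A^T\mathsf A'=\mathsf A'^T\mathsf A$ shows that $\mathsf A'(0)K\perp\operatorname{im}\mathsf A(0)$. Since $\det\mathsf A$ vanishes to order exactly $q=\dim K$, we have
$$\eta^\perp=\operatorname{im}\mathsf A(0)\oplus\mathsf A'(0)K.$$
The summands of an orthogonal direct sum decomposition of a nondegenerate space are nondegenerate.

Thus, locally, a holomorphic orthonormal frame identifies the normal bundle of $\mathcal Z$ with $\mathcal Z\times\mathbb C^{q+1}$. The unit normal bundle is $\mathcal Z\times\mathcal Q$, where
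$$\mathcal Q=\{\xi\in\mathbb C^{q+1}:\textstyle\sum\xi_j^2=1\}.$$
It has dimension $m$. The map $\zeta\mapsto\eta(\zeta)$ is an immersion, because the geodesic flow is locally biholomorphic. Its image is therefore open in $\mathcal Z\times\mathcal Q$.

*Step 3: reversal of the normal.*

Write the pullback of $\mathrm{vol}$ under the normal exponential map as $j(z,\xi)\,dz\,d\xi$. The function $j$ is holomorphic near $\xi=0$, and $j(z,0)=1$. Put $\xi=t\eta$ and compare with (11). For $(z,\eta)$ in an open subset of $\mathcal Z\times\mathcal Q$, the function $t\mapsto t^qj(z,t\eta)$ is a constant multiple of $\theta(i\pi+t)$.

Write $\theta(i\pi+t)=c\,t^q\sum_k a_kt^k$ with $a_0=1$. Then, for some fixed $z$,
$$j(z,t\eta)=\sum_k a_kt^k$$
for all $\eta$ in a nonempty open subset of $\mathcal Q$. So the degree $k$ homogeneous Taylor polynomial of $j(z,\cdot)$ equals $a_k$ on that open set.

Since $q\ge1$, the complex manifold $\mathcal Q$ is connected. Hence this polynomial equals $a_k$ on all of $\mathcal Q$. As $\mathcal Q=-\mathcal Q$, we conclude that $a_k=0$ for odd $k$. ∎

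Proposition 3 and parity give $\theta(t+2\pi i)=(-1)^{m+q}\theta(t)$. Since $\theta$ is an exponential polynomial,
$$\theta\in\mathbb C[e^{t/2},e^{-t/2}]. \tag{12}$$
In particular $u'(t)\to0$ as $t\to+\infty$.

## 4. Proofs of Theorem A and Corollary C

A *scalar Weyl invariant* is a complete contraction of a tensor product of covariant derivatives (of order $\ge0$) of the curvature. There are countably many. Prüfer, Tricerri and Vanhecke [PTV] proved that a Riemannian manifold on which all of them are constant is locally homogeneous.

**Proposition 4.** For every $o\in X$ there is a residual subset $\mathcal G$ of a nonempty open set in $S_oX$ with the following property. If $v_0\in\mathcal G$ and $t_k\to\infty$, then a subsequence of $(X,\gamma_{v_0}(t_k))$ converges, in the pointed smooth sense, to a simply connected homogeneous harmonic manifold with density $\theta$.

*Proof.* By Lemma 1 and (12), the entries of $M$ are algebraic over $\mathcal O(U)[e^{\pm t/2}]$. This ring is stable under differentiation. The functions algebraic over it are therefore stable under differentiation and field operations. They include the metric coefficients, and hence every scalar Weyl invariant $I(t,v)$.

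For $v$ in an open dense subset of $U_{\mathbb R}$, an algebraic equation for $I$ remains nontrivial when $v$ is fixed. Then $I(t,v)$ is a bounded algebraic function of $e^{t/2}$. By Puiseux's theorem, it converges as $t\to\infty$.

For $\varepsilon>0$, this open dense set is therefore covered by the closed sets
$$\{v\in U_{\mathbb R}:|I(t,v)-I(T,v)|\le\varepsilon\text{ for all }t\ge T\},\qquad T=1,2,\dots$$
By Baire's theorem, the union of their interiors is open and dense. Let $\mathcal G$ be the intersection of these unions over all $I$ and all rational $\varepsilon>0$.

Let $v_0\in\mathcal G$. Given $I$ and $\varepsilon$, there are $T$ and a neighborhood $U''$ of $v_0$ such that
$$|I(t,v)-I(T,v_0)|\le2\varepsilon\qquad\text{on }[T,\infty)\times U''.$$
By (6), the differential of the radial projection $\exp_o(tv)\mapsto v$ has norm at most $\sqrt{-u'(t)}$, which tends to zero. So for each fixed $L$, the ball $\mathbb B(\gamma_{v_0}(t_k),L)$ eventually lies in $[T,\infty)\times U''$. The oscillation of $I$ on these balls therefore tends to zero.

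The curvature and all its derivatives are bounded, and the injectivity radius is infinite. By Cheeger–Gromov compactness, a subsequence converges smoothly to a complete manifold $X_\infty$. All geodesics of $X_\infty$ minimize, so it is simply connected. It is harmonic with density $\theta$, and its scalar Weyl invariants are constant. By [PTV] it is locally homogeneous. Being complete and simply connected, it is homogeneous. ∎

**Proof of Theorem A.** The limit $X_\infty$ is noncompact, and it is non-flat because $\theta(i\pi)=0$. By [He, Cor. 1.2], it is homothetic to real hyperbolic space or to a Damek–Ricci space. Normalize the former to have curvature $-1$, and the latter as in [CK]. Their densities are then given by (1), whose first positive imaginary zero is $i\pi$. Since $\tau=\pi$, the homothety factor is $1$. ∎

**Proof of Corollary C.** Part 1 follows from (1).

For part 2, the case of a compact universal cover is Szabó's theorem [Sz]. It remains to treat a finite-volume quotient $\Gamma\backslash X$. By Poincaré recurrence, its forward recurrent unit vectors form a dense $G_\delta$ set. By the Kuratowski–Ulam theorem, there is $o\in X$ such that their lifts are residual in $S_oX$.

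Choose such a lift $v_0$ in $\mathcal G$, and times $t_k\to\infty$ with $\gamma_{v_0}(t_k)\to o$ modulo $\Gamma$. The limit in Proposition 4 is then $X$ itself. So $X$ is real hyperbolic or Damek–Ricci.

The isometry group of $X$ contains the lattice $\Gamma$, and hence is unimodular. The isometry group of a nonsymmetric Damek–Ricci space $S$ is $K\ltimes S$ with $K$ compact [BTV, Ch. 4]. That group is not unimodular, because $S$ is not. Thus $X$ is symmetric of rank one. ∎

## 5. Derivatives of eigenfunctions

Put $h=p/2+q$ and $\rho=h/2$. Let $\varphi_\lambda$ be the even solution of
$$\varphi''+u\varphi'=-(\lambda^2+\rho^2)\varphi,\qquad\varphi(0)=1.$$
By (1), it is holomorphic for $|\operatorname{Im}t|<\pi$, and
$$\varphi_\lambda(t)={}_2F_1\bigl(\rho+i\lambda,\rho-i\lambda;\tfrac n2;-\sinh^2\tfrac t2\bigr).$$
For real $\lambda$, the coefficients of this hypergeometric series are positive and asymptotic to a positive multiple of $k^{(q-3)/2}$. As $q\ge1$,
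$$\varphi_\lambda(iy)\to\infty\qquad(y\uparrow\pi,\ \lambda\in\mathbb R). \tag{13}$$

For even $K\in C_c^\infty(\mathbb R)$, put $\hat K(\lambda)=\int_XK(d(o,z))\varphi_\lambda(d(o,z))\,dz$. By (1), this is a Jacobi transform. We use two results from [Ko, §2].

- **Paley–Wiener theorem.** Even smooth functions supported in $[-T,T]$ correspond exactly to even entire functions that are $O((1+|\lambda|)^{-N}e^{T|\operatorname{Im}\lambda|})$ for all $N$.
- **Inversion.** $K(t)=\int_0^\infty\hat K(\lambda)\varphi_\lambda(t)\,d\sigma(\lambda)$, where $\sigma$ is a positive measure with polynomially bounded density.

If $f\in\mathcal E_{-\lambda^2-\rho^2}$, its mean over the sphere of radius $t$ about $x$ is $\varphi_\lambda(t)f(x)$. Hence
$$\int_XK(d(x,z))f(z)\,dz=\hat K(\lambda)f(x). \tag{14}$$

Let $b_z=d(\cdot,z)-d(o,z)$. Let $\mathcal B\subset C(X)$ be the compact set of locally uniform limits of $b_z$ as $z\to\infty$. We have $|\nabla b_z|=1$ away from $z$, and $\Delta b_z\to h$ locally uniformly. Elliptic estimates give $|\nabla b|=1$ and $\Delta b=h$ for $b\in\mathcal B$. Thus
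$$e^{-\alpha b}\in\mathcal E_{\alpha(\alpha-h)}\qquad(\alpha\in\mathbb C).$$

Formulas of the following kind are familiar under purely exponential growth (compare [BKP]). We include a short proof by Patterson's construction.

**Lemma 5.** There is a probability measure $\nu$ on $\mathcal B$ such that, for real $\lambda$,
$$\varphi_\lambda(d(x,y))=\int_{\mathcal B}e^{-(\rho+i\lambda)b(x)}e^{-(\rho-i\lambda)b(y)}\,d\nu(b). \tag{15}$$

*Proof.* Push forward the probability measures $c_\varepsilon e^{-(h+\varepsilon)d(o,z)}dz$ by $z\mapsto b_z$. By (1), $c_\varepsilon\to0$ as $\varepsilon\downarrow0$. So a subsequence converges weakly to a probability measure $\nu$ on $\mathcal B$. The right side of (15) is the limit of
$$c_\varepsilon\int_Xe^{-(\rho+i\lambda)d(x,z)}e^{-(\rho-i\lambda+\varepsilon)d(y,z)}\,dz.$$
It therefore depends only on $d(x,y)$. It belongs to $\mathcal E_{-\lambda^2-\rho^2}$ as a function of $x$, and equals $1$ at $x=y=o$. These properties characterize $\varphi_\lambda(d(x,y))$. ∎

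**Lemma 6.** For $0<r<\pi/2$ there are $T=T(r)$ and $C=C(r,\mu,p,q)$ such that
$$|(f\circ\gamma)^{(j)}(0)|\le C\,j!\,r^{-j}\,\|f\|_{L^2(\mathbb B(\gamma(0),T))}$$
for all $f\in\mathcal E_\mu$, all unit speed geodesics $\gamma$ and all $j\ge0$.

*Proof.* Choose $y_0<\pi$ and $\varepsilon>0$ with $2e^{\pi\varepsilon/2}/y_0\le1/r$.

We first bound the derivatives of $\varphi_\lambda$ for $\lambda\ge0$. Differentiating (15) along a geodesic, $j$ times in each variable, shows that $(-1)^j\varphi_\lambda^{(2j)}(0)\ge0$. So $\psi(y)=\varphi_\lambda(iy)$ has nonnegative Taylor coefficients. It satisfies
$$\psi''+\bigl(\tfrac p2\cot\tfrac y2+q\cot y\bigr)\psi'=(\lambda^2+\rho^2)\psi.$$
On $(0,y_0]$ the coefficient of $\psi'$ is at least $-a$, for some $a\ge0$. The function $k=\psi'/\psi\ge0$ thus satisfies $k(0)=0$ and $k'\le\lambda^2+\rho^2+ak-k^2$. It follows that $k\le\lambda+\rho+a$, and hence
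$$|\varphi_\lambda^{(2j)}(0)|\le(2j)!\,y^{-2j}\psi(y)\le C(2j)!\,y^{-2j}e^{\lambda y}\qquad(0<y\le y_0). \tag{16}$$

Write $\mu=-\lambda_0^2-\rho^2$. Suppose that $K$ is supported in $[-T,T]$ and $\hat K(\lambda_0)=1$. Radiality of convolutions, (14) and inversion give
$$\int_XK(d(\gamma(t),z))\,\overline{K(d(\gamma(s),z))}\,dz=\int_0^\infty|\hat K(\lambda)|^2\varphi_\lambda(t-s)\,d\sigma(\lambda).$$
Differentiate (14) along $\gamma$, apply the Cauchy–Schwarz inequality, and use this identity. The result is
$$|(f\circ\gamma)^{(j)}(0)|^2\le\|f\|^2_{L^2(\mathbb B(\gamma(0),T))}\int_0^\infty|\hat K(\lambda)|^2\,|\varphi_\lambda^{(2j)}(0)|\,d\sigma(\lambda). \tag{17}$$

We let $K$ depend on $j$, in the manner of Ehrenpreis's cutoffs. Fix an even Paley–Wiener function $\chi$ of type $1$ with $\chi(\lambda_0)=1$. Write $\operatorname{sinc}x=\sin x/x$. For large $j$, define
$$\hat K_j(\lambda)=\chi(\lambda)\left(\frac{\operatorname{sinc}(\lambda/(\varepsilon j))}{\operatorname{sinc}(\lambda_0/(\varepsilon j))}\right)^{j}.$$
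Then $K_j$ is supported in $[-T,T]$ with $T=1+1/\varepsilon$. Also, $\operatorname{sinc}(\lambda_0/(\varepsilon j))^j\to1$.

For $\lambda\ge0$, put $\kappa=\max(1,\lambda/(\varepsilon j))$. Then $|\hat K_j(\lambda)|\le C|\chi(\lambda)|\kappa^{-j}$. Apply (16) with $y=y_0/\kappa$, noting that $\lambda y\le\pi\varepsilon j$. The integral in (17) is at most
$$C(2j)!\,y_0^{-2j}e^{\pi\varepsilon j}\int_0^\infty|\chi|^2d\sigma\le C'(j!)^2r^{-2j}.$$
For the finitely many remaining $j$, use $\hat K=\chi$. ∎

## 6. Proof of Theorem B

### Analytic continuation

For $f\in\mathcal E_\mu$ and $v\in TX$, let $f_j(v)=(f\circ\gamma_v)^{(j)}(0)/j!$. This is a homogeneous polynomial of degree $j$ on each tangent space. Define
$$\tilde f(v)=\sum_{j\ge0}i^jf_j(v).$$
By Lemma 6, the series converges on $\Xi$ and satisfies (2). Moreover, for each unit speed geodesic $\gamma$, the function $f\circ\gamma$ continues to the strip $|\operatorname{Im}t|<\pi/2$, and
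$$\tilde f(y\dot\gamma(s))=(f\circ\gamma)(s+iy). \tag{18}$$

We show that $\tilde f$ is real-analytic, by Bernstein's classical argument. In this argument, $\|f\|$ denotes the supremum of $|f|$ on a sufficiently large fixed compact set.

Lemma 6 bounds the homogeneous Taylor polynomials of $f$ in normal coordinates. By polarization, $f$ extends holomorphically to a complex coordinate ball independent of $f$, with bound $C\|f\|$. Near the zero section, $\tilde f$ is the composition of this extension with the analytic local diffeomorphism $v\mapsto\exp(iv)$.

Now fix a unit vector $v_0$. Cauchy's estimates show that the $f_j$ extend to a fixed polydisc about $v_0$, in complexified coordinates on the unit tangent bundle, with $|f_j|\le C\|f\|L^j$ for some $L\ge1/r$. On the real points of the polydisc, Lemma 6 gives $|f_j|\le C\|f\|r^{-j}$.

Apply the two-constants theorem in each variable. For any small $\epsilon>0$, we obtain
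$$|f_j|\le C\|f\|\bigl(L^\epsilon r^{-(1-\epsilon)}\bigr)^j$$
on a smaller polydisc independent of $j$ and $f$. Since $r<\pi/2$ and $\epsilon$ are arbitrary, $\tilde f$ is real-analytic on $\Xi$.

These bounds are uniform on bounded subsets of $\mathcal E_\mu$. This justifies the continuations and differentiations under $\int d\nu$ below.

### The complex structure, and part 2

For eigenfunctions $f^0,\dots,f^n$ with arbitrary eigenvalues,
$$d\tilde f^0\wedge\dots\wedge d\tilde f^n=0. \tag{19}$$
Indeed, near the zero section these are holomorphic functions of $n$ complex variables, and the identity extends to $\Xi$ by analyticity.

Put $e_b=e^{-\rho b}$. Differentiate (15), with $\lambda=0$, once in each variable on the diagonal. This gives
$$g=\frac n{\rho^2}\int_{\mathcal B}de_b\otimes de_b\,d\nu(b). \tag{20}$$

We claim that no nonzero real tangent vector of $\Xi$ is annihilated by all the $d\tilde e_b$. On the zero section this follows from (20).

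Consider a point $yv$ with $|v|=1$ and $0<y<\pi/2$. A real tangent vector there has the form $\partial_\epsilon(yv_\epsilon)|_{\epsilon=0}$. It corresponds to the real Jacobi field $J=\partial_\epsilon\gamma_{v_\epsilon}|_{\epsilon=0}$, not necessarily normal. The value of $d\tilde f$ on it is the continuation of $df(J(t))$ to $t=iy$.

On the $2n$-dimensional space of Jacobi fields, define the bilinear form
$$G(t)(J_1,J_2)=\langle J_1(t),J_2(t)\rangle.$$
By (20), $G$ continues holomorphically to $|t|<\pi/2$. In orthonormal coordinates on the initial data, the map $J\mapsto(J(t),J(s))$ has determinant $\pm(t-s)\theta(t-s)$ for real $t,s$. Hence
$$\det\bigl(G(t)+G(s)\bigr)=\bigl((t-s)\theta(t-s)\bigr)^2.$$
This identity continues to complex $t,s$. Since $\theta(2iy)\ne0$,
$$G(iy)+\overline{G(iy)}\quad\text{is invertible}. \tag{21}$$
If all the $d\tilde e_b$ annihilate the real field $J$, then (20) gives $G(iy)J=0$. Conjugating and using (21), we get $J=0$. This proves the claim.

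At each point of $\Xi$, the complex span of all the $d\tilde f$ has dimension at most $n$, by (19). By the claim, this span and its conjugate generate the complexified cotangent space. So some $n$ of the functions $\tilde f$ form a local diffeomorphism to $\mathbb C^n$. By (19), every other $\tilde f$ is holomorphic in this chart.

These charts define a complex structure on $\Xi$ for which all the $\tilde f$ are holomorphic. It is adapted by (18). This proves part 2 and the first assertion of part 1.

We also note that
$$g_{\mathbb C}=\frac n{\rho^2}\int_{\mathcal B} d\tilde e_b\otimes d\tilde e_b\,d\nu(b)$$
is a holomorphic extension of $g$. It is nondegenerate on holomorphic tangent spaces, because (21) forces $G(iy)$ to have rank at least $n$.

### Part 3 and the Stein property

Write $\mu=\alpha(\alpha-h)$ with $\operatorname{Re}\alpha\ge\rho$. Then $\alpha=\kappa(\rho+i\lambda)$ with $\kappa\ge1$ and $\lambda\in\mathbb R$.

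For $b\in\mathcal B$, the extensions of $e^b$ and $e^{-b}$ have product $1$. Since $\Xi$ is simply connected, $b$ has a holomorphic extension $\tilde b$, and $e^{-\alpha b}$ extends to $e^{-\alpha\tilde b}$.

Let $(v_k)$ have no accumulation point in $\Xi$. The family $\{e^{-\alpha b}:b\in\mathcal B\}$ is bounded in the Fréchet space $\mathcal E_\mu$. The functionals $f\mapsto\tilde f(v_k)$ are continuous by (2). By the Banach–Steinhaus theorem, it suffices to show that
$$\sup_{b\in\mathcal B}|e^{-\alpha\tilde b(v_k)}|$$
is unbounded in $k$. After passing to a subsequence, there are two cases.

*Case 1: $|v_k|\to\pi/2$.* Continue (15) along the unit speed geodesic in the direction of $v_k$, to the times $\pm i|v_k|$. By (13),
$$\int_{\mathcal B}|e^{-\alpha\tilde b(v_k)}|^{2/\kappa}\,d\nu(b)=\varphi_\lambda(2i|v_k|)\to\infty.$$

*Case 2: $|v_k|\le r<\pi/2$, and the foot points $x_k$ tend to infinity.* Let $b_k\in\mathcal B$ be the Busemann function of the ray from $o$ through $x_k$. Then $b_k(x_k)=-d(o,x_k)$. Apply (2) to $e^{\alpha b_k}\in\mathcal E_{\alpha(\alpha+h)}$. Since $b_k$ is 1-Lipschitz,
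$$|e^{\alpha\tilde b_k(v_k)}|\le Ce^{-d(o,x_k)\operatorname{Re}\alpha}\to0.$$
The reciprocal therefore tends to infinity.

This proves part 3. In particular, $\Xi$ is holomorphically convex. Global holomorphic functions also provide local coordinates everywhere. By Grauert's characterization of Stein manifolds, $\Xi$ is Stein, which completes part 1.

### Part 4

Use the coordinates $(V,Z,t)$ of [CK] on $S$. The formula for the Laplacian in [CK, §4.1] shows that the components of $V$ and $Z$ are harmonic, and that $e^{\pm t/2}$ are eigenfunctions. Their extensions define a holomorphic map
$$\iota:\Xi\to S_{\mathbb C}=N_{\mathbb C}\rtimes\mathbb C^*.$$
It is the identity on $S$. By the identity theorem, it is $S$-equivariant and pulls the left-invariant holomorphic metric of $S_{\mathbb C}$ back to $g_{\mathbb C}$. Since $g_{\mathbb C}$ is nondegenerate, $\iota$ is locally biholomorphic.

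Every element of $\mathfrak s$ lies in a subalgebra
$$\mathfrak s_0=\operatorname{span}(V_0,J_{Z_0}V_0,Z_0,H),\qquad |V_0|=|Z_0|=1.$$
The corresponding subgroup $S_0$ is a totally geodesic complex hyperbolic plane [BTV, Ch. 4]. By (18), the restriction of $\iota$ to $\Xi\cap TS_0$ is the usual diffeomorphism onto the crown of this symmetric space [AG, BHH]. By the mixed model theorem in [CK, §3], that crown is $\mathrm{Cr}(S_0)$.

By its definition, $\mathrm{Cr}(S)\cong S\times\mathcal D$, where $\mathcal D\subset\mathfrak s$ is cut out by inequalities in $|V|,|Z|,t$ that do not depend on $S$. Hence $\iota(\Xi)=\mathrm{Cr}(S)$.

Modulo $S$, the map $\iota$ induces a map from the ball of radius $\pi/2$ in $\mathfrak s$ to $\mathcal D$. On each $\mathfrak s_0$ it is one and the same homeomorphism onto $\mathcal D\cap\mathfrak s_0$. It is therefore proper, and so is $\iota:\Xi\to\mathrm{Cr}(S)$. Thus $\iota$ is a covering of the simply connected domain $\mathrm{Cr}(S)$, and hence a biholomorphism. ∎
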